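\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\MY}{\operatorname{MY}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\B}{\mathbb B}
\newcommand{\Sy}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
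\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\HH}{\mathbf H}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\Cas}{\mathcal C}

\title{Almost equality in the Miyaoka-Yau inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Yau's uniformization theorem is stable in every dimension. If a canonically polarized manifold nearly attains the Miyaoka-Yau equality, relative to its volume, then its K\"ahler-Einstein metric is nearly complex hyperbolic on large balls around most points, and is uniformly non-collapsed at these points. The proof rests on an $L^2$ pinching theorem for symmetric spaces of non-compact type, in which non-collapsing is a conclusion and not a hypothesis. As applications, we obtain a volume inequality for fibrations over curves, and we show that the slopes of Kodaira fibrations are bounded away from $3$.
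\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a compact complex manifold of dimension $n\ge2$ with ample canonical bundle. The Miyaoka-Yau inequality states that
$$
\MY(X):=\frac{\big(2(n+1)c_2(X)-nc_1(X)^2\big)\cdot K_X^{n-2}}{K_X^n}\ \ge 0,
$$
and Yau's uniformization theorem states that equality holds exactly when $X$ is a quotient of the unit ball $\B\subset\C^n$. The inequality is due to Miyaoka \cite{Miy77} for surfaces and to Yau \cite{Yau77} in general. Simpson \cite{Sim88} recovered both statements from the Kobayashi-Hitchin correspondence for Higgs bundles, and Greb-Kebekus-Peternell-Taji \cite{GKPT19} extended them to singular varieties. For big canonical or anticanonical divisors, the inequality was proved by Iwai-Jinnouchi-Zhang \cite{IJZ25}. Its equality case was studied by Zhang-Zhang-Zhang \cite{ZZZ26} and, through the Kobayashi-Hitchin correspondence for nef and big classes, by Jinnouchi \cite{Jin26}.

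These structure theorems require exact equality. In this paper we describe what happens near it. For Fano manifolds of a given dimension the question does not arise, because their Chern numbers take finitely many values. When $K_X$ is ample, however, $\MY(X)$ takes arbitrarily small positive values; see \cite{Som84} for surfaces and the branched covers of \cite{ST22}, \cite{GH25} in higher dimension. Such manifolds are not ball quotients, and their curvature need not be nearly constant everywhere (Example \ref{example}). We show that they are nevertheless uniformized by the ball, up to a small error, on most of their volume.

\subsection{Stability of the uniformization theorem}

Let $\omega_X$ and $\omega_\B$ be the K\"ahler-Einstein metrics of $X$ and $\B$, normalized by $\Ric(\omega)=-\omega$. Let $\B_R\subset\B$ be the geodesic ball of radius $R$ around the origin. Our main result is the following.

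\begin{mainthm}[see Section \ref{end}]\label{A}
Let $n\ge2$ and $\varepsilon>0$. There is $r_0=r_0(n,\varepsilon)>0$, and for each $R\ge r_0$ there is $\delta=\delta(n,\varepsilon,R)>0$, with the following property. Let $X$ be an $n$-dimensional compact complex manifold with $K_X$ ample and $\MY(X)\le\delta$. Then there is a subset $X^\circ\subset X$ with $\vol(X^\circ)\ge(1-\varepsilon)\vol(X)$ such that each $x\in X^\circ$ is the image of the origin under a holomorphic immersion $\phi:\B_R\to X$ satisfying:
\begin{enumerate}
\item $\|\phi^*\omega_X-\omega_\B\|_{C^2(\B_R)}\le\varepsilon$;
\item $\phi$ is injective on $\B_{r_0}$.
\end{enumerate}
\end{mainthm}

No assumption is made on the volume, the diameter or the injectivity radius of $X$.

The number $\MY(X)$ is a multiple of the mean square of the difference between the curvatures of $\omega_X$ and $\omega_\B$. For $n=2$ the $L^2$-norm of the curvature is scale invariant, and one can use the $\varepsilon$-regularity theorems of Anderson \cite{And92} and Cheeger-Tian \cite{CT06}, which allow collapsing. For $n\ge3$ it lies below the critical exponent $n$. The theory of integral curvature bounds (e.g.\ \cite{PW97}) needs exponents larger than $n$, and the $L^2$ theory of Cheeger-Colding-Tian \cite{CCT02} assumes a lower bound for the volume of unit balls. The main difficulty in Theorem \ref{A} is to prove such a bound at most points.

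We do this in a Riemannian setting. Let $\Sy=G/K$ be an irreducible symmetric space of non-compact type. An \emph{$\Sy$-manifold} is a closed Riemannian manifold $M$ whose holonomy is reduced to $K$, and $\W(M)^2$ denotes the mean square of the difference between the curvatures of $M$ and $\Sy$ (Definition \ref{Smfd}). For the real hyperbolic space these are all the closed oriented Riemannian manifolds of the same dimension. For $\B$ they are the compact K\"ahler manifolds.

\begin{mainthm}[see Theorem \ref{limit}]\label{B}
Let $\Lambda,\varepsilon>0$. There is $v=v(\Sy,\Lambda,\varepsilon)>0$, and for each $R>0$ there is $\delta=\delta(\Sy,\Lambda,\varepsilon,R)>0$, with the following property. Let $M$ be an $\Sy$-manifold with
$$
\Ric\ge-\Lambda,\qquad \diam M\ge\Lambda^{-1},\qquad \W(M)\le\delta .
$$
Then every $x$ outside a set of volume at most $\varepsilon\vol(M)$ satisfies:
\begin{enumerate}
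\item $\vol B(x,1)\ge v$;
\item $B(x,R)$ is $\varepsilon$-close, in the pointed Gromov-Hausdorff distance, to a ball of radius $R$ in $\Gamma\backslash\Sy$ for some discrete subgroup $\Gamma\subset G$.
\end{enumerate}
\end{mainthm}

The proof uses the frame bundle of $M$, whose canonical vector fields satisfy the commutation relations of $G$ up to a curvature term. This point of view is that of Min-Oo and Ruh \cite{MR81}, who assume pointwise pinching. We show that smallness in $L^2$ is enough to obtain, in the limit, a unitary representation of $G$. The collapsed directions then form a random subspace of the Lie algebra with a $G$-invariant law. Furstenberg's proof of the Borel density theorem \cite{Fur76} shows that this subspace is zero. For manifolds which are exactly locally symmetric, the corresponding statements belong to the theory of invariant random subgroups \cite{ABB17}, \cite{Gel18}. To pass to Theorem \ref{A} we exclude orbifold points, using \cite{CCT02} and the peak sections of Donaldson-Sun \cite{DS14}.

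\subsection{Fibrations over curves}

Let $f:X\to\Sigma$ be a surjective morphism onto a curve of genus $b\ge2$, with general fibre $F$. The inequality $K_X^n\ge n(2b-2)K_F^{n-1}$ always holds, and it is an equality for products. Near the Miyaoka-Yau equality the factor $n$ becomes quadratic. Recall also that a \emph{Kodaira fibration} is a compact complex surface with a holomorphic submersion onto a curve which is not locally trivial.

\begin{mainthm}[see Section \ref{secC}]\label{C}
\begin{enumerate}
\item For each $n\ge2$ there are $\delta_n,\theta_n>0$ such that, if $K_X$ is ample and $\MY(X)\le\delta_n$, then every $f:X\to\Sigma$ as above satisfies
$$
K_X^n\ge\Big(\frac{n(n+1)}2+\theta_n\Big)(2b-2)K_F^{n-1}.
$$
\item There is a universal constant $\theta>0$ such that every Kodaira fibration satisfies $c_1^2\le(3-\theta)c_2$.
\end{enumerate}
\end{mainthm}

For Kodaira fibrations, the strict inequality $c_1^2<3c_2$ is due to Liu \cite{Liu96}; see also Koziarz-Mok \cite{KM10} for submersions from ball quotients of any dimension. Catanese-Rollenske \cite{CR09} constructed examples with $c_1^2/c_2=8/3$. LeBrun asked whether the slope $c_1^2/c_2$ can be bounded away from $3$ (see \cite{LeB00} and the introduction of \cite{CR09}). Theorem \ref{C} (2) shows that it can.

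\begin{rema}
Our constants come from compactness arguments and are not explicit. We do not treat singular varieties, nor canonical bundles which are only nef and big.
\end{rema}

\section{Preliminaries and Definitions}

\subsection{Frame bundles}

Let $\Sy=G/K$ be an irreducible symmetric space of non-compact type, of dimension $N$ and with base point $o$. Here $G$ is the identity component of the isometry group. It is simple and non-compact with trivial center, and $K$ is compact and connected. Write $\g=\fp\oplus\fk$ with $\fp=T_o\Sy$. A multiple of the Killing form restricts to the metric on $\fp$. Changing its sign on $\fk$ gives an inner product on $\g$. Fix an orthonormal basis $e_1,\dots,e_q$ of $\g$ whose first $N$ vectors span $\fp$.

\begin{defi}\label{Smfd}
An \emph{$\Sy$-manifold} is a closed connected Riemannian $N$-manifold $M$ together with a principal $K$-subbundle $\pi:P\to M$ of the bundle of linear isometries $\fp\to T_xM$ which is preserved by parallel transport. In a frame $p\in P$ the curvature of $M$ is a map $\Rm_p:\bigwedge^2\fp\to\fk$. We put
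$$
W=\Rm_\Sy-\Rm,\qquad \W(M)^2=\frac1{\vol M}\int_M|W|^2\,d\vol .
$$
\end{defi}

Let $D_\xi$ be the standard horizontal vector field on $P$ if $\xi\in\fp$, and the generator of the $K$-action if $\xi\in\fk$. Extend this linearly to $\g$, and set $W(\xi,\eta)=0$ if $\xi$ or $\eta$ lies in $\fk$. The structure equations read
\begin{equation}\label{bracket}
[D_\xi,D_\eta]=D_{[\xi,\eta]}+D_{W(\xi,\eta)} ,
\end{equation}
and the last term is vertical. Put $D_a=D_{e_a}$, $Du=(D_au)_a$ and $D^2u=(D_aD_bu)_{a,b}$.

We give $P$ the metric and orientation for which $(D_a)$ is a positive orthonormal frame. The volume measures of $P$ and $M$, normalized to have mass one, are both denoted by $\mu$. Norms $\|\cdot\|_s$ refer to $\mu$, while $\vol$ is not normalized. By (\ref{bracket}) each $D_\xi$ is divergence free, so $\Delta=\sum_aD_a^2$ is the Laplacian of $P$. It commutes with $K$, and on $K$-invariant functions it is the Laplacian of $M$. We put
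$$
T_t=e^{t\Delta},\qquad \Delta_K=\sum_{a>N}D_a^2,\qquad \Cas=\Delta-2\Delta_K .
$$
Thus $\Cas$ is given by the same formula as the Casimir element of $\g$.

A \emph{type} $\tau$ is a finite set of irreducible representations of $K$ which is stable under conjugation. Let $\Pi_\tau$ be the corresponding projection. A function $u$ \emph{has type $\tau$} if $\Pi_\tau u=u$. For $\kappa\in\fk$, the operators $\Pi_\tau$ and $D_\kappa\Pi_\tau$ are convolutions with smooth functions on $K$. Hence they are bounded on every $L^s$, uniformly in $M$. If $u$ has type $\tau$, then $D_\xi u$ has a type $\tau'$ which depends only on $\tau$.

Every $g\in G$ is uniquely of the form $\exp(\xi)k$ with $\xi\in\fp$ and $k\in K$. Let $p\cdot g$ be the frame obtained from $p$ by flowing along $D_\xi$ for unit time and then applying $k$. The map $p\mapsto p\cdot g$ is a bijection which preserves $\mu$. It does not define an action of $G$, but $(pk)\cdot g=p\cdot(kg)$ and $p\cdot(gk)=(p\cdot g)k$ for $k\in K$. We define
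$$
E_p:\Sy\to M,\qquad E_p(go)=\pi(p\cdot g).
$$
This is the exponential map of $M$ in the frame $p$. It satisfies $E_{pk}=E_p\circ k$ and $d(E_pz,\pi p)\le d(z,o)$.

\subsection{Ultraproducts and Nelson's theorem}

Let $(P_j,\mu)$ be a sequence of probability spaces, and fix a non-principal ultrafilter. Let $\mathbf L$ be the ultraproduct of the Hilbert spaces $L^2(P_j)$, and let $(\Omega,\mu)$ be the ultraproduct of the $P_j$ with its Loeb measure \cite{Loe75}. We use the following standard facts. The space $L^2(\Omega)$ is the closure in $\mathbf L$ of the uniformly bounded sequences. A sequence bounded in $L^4$ defines an element of $L^2(\Omega)$, namely its pointwise limit along the ultrafilter. Integrals of uniformly bounded sequences pass to the limit.

\begin{theo}[\cite{Nel59}, Theorem 5]\label{nelson}
Let $\xi\mapsto D_\xi$ be a representation of $\g$ by skew-symmetric operators on a dense invariant subspace $\A$ of a Hilbert space. If $\sum_aD_a^2$ is essentially self-adjoint on $\A$, then there is a unitary representation $U$ of the universal cover of $G$ such that the closure of $D_\xi$ generates $U(\exp t\xi)$ for every $\xi\in\g$.
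\end{theo}

\subsection{K\"ahler-Einstein metrics and non-collapsed limits}

For $\Sy=\B$ we have $G=PU(n,1)$, $K=U(n)$ and $N=2n$. If $K_X$ is ample, then $(X,\omega_X)$ is a $\B$-manifold. The Chern-Weil formula \cite{CO75}, \cite{Yau77} gives
\begin{equation}\label{CW}
\MY(X)=\mathrm{const}(n)\,\W(X)^2,\qquad \vol(X)=\frac{(2\pi)^n}{n!}K_X^n\ge\frac{(2\pi)^n}{n!},
\end{equation}
with a positive constant. By Bishop's inequality, $\diam X$ is therefore bounded below in terms of $n$.

\begin{theo}\label{CC}
Let $(M_j,x_j)$ be complete $N$-manifolds with $\Ric\ge-\Lambda$ and $\vol B(x_j,1)\ge v>0$, converging to $(Y,y_0)$ in the pointed Gromov-Hausdorff sense.
\begin{enumerate}
\item \emph{\cite{CC97}} The volume measures converge to the Hausdorff measure $\mathcal H^N$. No iterated tangent cone of $Y$ is a Euclidean half-space.
\item \emph{\cite{And90}, \cite{CC97}} If $\Ric=-g$ on $M_j$, then the set $Y_{\rm reg}$ of points with a Euclidean tangent cone is an open manifold, and the convergence is smooth on it.
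\item \emph{\cite{CCT02}, \cite{Che03}} Suppose in addition that the $M_j$ are K\"ahler. Let $y_j\to y$, assume that a tangent cone at $y$ splits off $\R^{N-4}$, and assume that
$$
\lim_{r\to0}\limsup_{j\to\infty}\,r^{4-N}\int_{B(y_j,r)}|\Rm|^2\,d\vol=0 .
$$
Then $y\in Y_{\rm reg}$.
\end{enumerate}
\end{theo}

The next fact is well known (cf.\ \cite{EKP06}). It is a topological counterpart of Schlessinger's rigidity theorem for quotient singularities.

\begin{lemm}\label{stein}
Let $k\ge3$, and let $\Gamma_0\subset U(k)$ be a nontrivial finite group acting freely on $S^{2k-1}$. There is no compact complex manifold $S$ with strongly pseudoconvex boundary contactomorphic to $S^{2k-1}/\Gamma_0$ which carries a strictly plurisubharmonic function.
\end{lemm}

\begin{proof}
Such an $S$ is a connected Stein domain, so it is built from its boundary by attaching handles of index at least $k\ge3$. Hence $\pi_1(S)=\pi_1(\partial S)=\Gamma_0$, and the universal cover of $S$ is a Stein filling of the standard contact sphere. By the Eliashberg-Floer-McDuff theorem \cite{McD91}, such a filling is diffeomorphic to a ball. This gives $1=|\Gamma_0|\,\chi(S)$, which is impossible.
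\end{proof}

\section{Proof of Theorem \ref{A}}

\begin{notation}\label{nota}
Throughout this section, $M_j$ is a sequence of $\Sy$-manifolds with frame bundles $P_j$ such that
$$
\Ric\ge-\Lambda,\qquad \diam M_j\ge\Lambda^{-1},\qquad \W(M_j)\to0 .
$$
We fix a non-principal ultrafilter and form $\mathbf L$ and $\Omega$ from the $P_j$. Constants $C$ do not depend on $j$.
\end{notation}

\subsection{Preliminary results}

\begin{lemm}\label{bochner}
Let $M$ be an $\Sy$-manifold with $\W(M)\le1$. Let $u,v$ be smooth real functions of type $\tau$ on $P$ with $\|u\|_\infty+\|\Delta u\|_2\le1$ and $\|v\|_\infty+\|\Delta v\|_2\le1$. Then for $|\xi|,|\eta|\le1$ the following hold, with $C=C(\Sy,\tau)$:
\begin{enumerate}
\item $\|Du\|_4+\|D^2u\|_2\le C$;
\item $|\langle D_\xi u,D_\eta v\rangle-\langle D_\eta u,D_\xi v\rangle-\langle D_{[\xi,\eta]}u,v\rangle|\le C\,\W(M)$;
\item $|\langle D_\xi u,\Cas v\rangle+\langle\Cas u,D_\xi v\rangle|\le C\,\W(M)$.
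\end{enumerate}
\end{lemm}

\begin{proof}
Note that $\|Du\|_2^2=-\langle\Delta u,u\rangle\le1$, and likewise for $v$. The vertical derivatives of $u$ are uniformly bounded, since $u$ has type $\tau$.

(1) Put $I=\|D^2u\|_2$. From $\int(D_au)^4=-3\int u\,(D_au)^2D_a^2u$ we get $\|Du\|_4^2\le CI$. Two integrations by parts give
$$
I^2=\|\Delta u\|_2^2+\frac12\sum_{a,b}\|[D_a,D_b]u\|_2^2-\sum_{a,b}\langle D_bu,[D_a,D_b]D_au\rangle .
$$
By (\ref{bracket}) we have $|[D_a,D_b]u|\le C(|Du|+|W|)$, so the second term is bounded. Since $D_au$ has type $\tau'$, its vertical derivatives have $L^4$-norm at most $C\|Du\|_4$. So the last term is at most $C(I+\|W\|_2\|Du\|_4^2)\le CI$ in absolute value. Thus $I^2\le C(1+I)$, which proves (1).

(2) The expression inside the absolute value equals $\langle D_{W(\xi,\eta)}u,v\rangle$, and $|D_{W(\xi,\eta)}u|\le C|W|$.

(3) The expression equals $\langle[\Cas,D_\xi]u,v\rangle$. Expand it by (\ref{bracket}). The terms without $W$ cancel because the Casimir element is central. What remains is
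$$
\sum_{a\le N}\Big(-\langle D_{W(e_a,\xi)}u,D_av\rangle+\langle D_{W(e_a,\xi)}D_au,v\rangle\Big).
$$
This is bounded by $C\|W\|_2\big(\|u\|_\infty\|Dv\|_2+\|Du\|_2\|v\|_\infty\big)$.
\end{proof}

\subsection{Construction of a unitary representation}

Let $\A_0\subset\mathbf L$ consist of the classes of sequences $(u_j)$ of smooth functions which have one common type and satisfy $\sup_j\|\Delta^ku_j\|_\infty<\infty$ for all $k\ge0$. Let $\HH\subset L^2(\Omega)$ be the closure of $\A_0$.

The group $K$ and the semigroup $T_t$ act termwise on $\mathbf L$. They preserve $\A_0$ and act continuously on its elements, so they act strongly continuously on $\HH$. The generator of $T_t$ on $\HH$ is a nonpositive self-adjoint operator, again denoted by $\Delta$. It acts termwise on $\A_0$, and $\A_0$ is a core for it, being dense and $T_t$-invariant. We put $\HH^1=\Dom(-\Delta)^{1/2}$.

For a smooth probability density $\psi$ with compact support in $(0,\infty)$, put $T_\psi=\int\psi(t)T_t\,dt$. Since $\Delta^kT_\psi=(-1)^k\int\psi^{(k)}(t)T_t\,dt$, the operators $\Delta^kT_\psi$ are bounded on $L^\infty$, uniformly in $j$. Hence
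\begin{equation}\label{smoothing}
(\Pi_\tau T_\psi f_j)\in\A_0\quad\text{for every uniformly bounded sequence }(f_j).
\end{equation}

\begin{lemm}\label{member}
If $\|f_j\|_4+\|Df_j\|_2$ is bounded, then $(f_j)\in\HH$.
\end{lemm}

\begin{proof}
We have $\|T_tf_j-f_j\|_2\le\sqrt t\,\|Df_j\|_2$, so $f_j$ is approximated in $L^2$ by $T_\psi f_j$, uniformly in $j$. By the $L^4$-bound we may then replace $f_j$ by a bounded truncation $f_j'$. The functions $w_j=T_\psi f_j'$ have $\|Dw_j\|_2\le C$. Since the eigenvalues of $-\Delta_K$ tend to infinity, $\|w_j-\Pi_\tau w_j\|_2$ is uniformly small for $\tau$ large. We conclude by (\ref{smoothing}).
\end{proof}

For $u=(u_j)\in\A_0$, Lemmas \ref{bochner} (1) and \ref{member} show that $D_\xi u:=(D_\xi u_j)$ belongs to $\HH$. We have
\begin{equation}\label{energy}
\sum_a\|D_au\|^2=-\langle\Delta u,u\rangle .
\end{equation}
So $D_\xi$ is well defined, and it extends to a bounded map $\HH^1\to\HH$ which is skew-symmetric on $\HH^1$.

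\begin{prop}\label{rep}
There is a unitary representation $U$ of $G$ on $\HH$ with the following properties.
\begin{enumerate}
\item If $u=(u_j)\in\HH$, then $U(g)u$ is the class of the functions $p\mapsto u_j(p\cdot g)$.
\item $U(g)$ preserves $\HH^1$, and $D_\eta U(g)u=U(g)D_{\Ad(g^{-1})\eta}u$ for $u\in\HH^1$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{1st Step}: We construct a representation of the universal cover of $G$. Let $\A\supset\A_0$ be the space of vectors in $\bigcap_k\Dom\Delta^k$ which have some type. On $\Pi_\tau\HH$ the operator $\Delta_K$ is bounded and commutes with $\Delta$. So $\Cas$ is self-adjoint there, and $\Cas^k$ has the same domain as $\Delta^k$.

By Lemma \ref{bochner} (3),
$$
\langle D_\xi u,\Cas v\rangle=-\langle\Cas u,D_\xi v\rangle\qquad(u,v\in\A_0).
$$
Since $\Pi_\tau\A_0$ is a core for $\Delta$ on $\Pi_\tau\HH$, this identity extends to all $u,v\in\Dom\Delta$ which have some type. If $u\in\A$, its right-hand side equals $\langle D_\xi\Cas u,v\rangle$. Therefore $D_\xi u\in\Dom\Cas$ and $\Cas D_\xi u=D_\xi\Cas u$. By iteration, $D_\xi\A\subset\A$.

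In the same way, Lemma \ref{bochner} (2) gives $[D_\xi,D_\eta]=D_{[\xi,\eta]}$ on $\A$. By (\ref{energy}) we have $\sum_aD_a^2=\Delta$ on $\A$, and this operator is essentially self-adjoint because $\A\supset\A_0$. Theorem \ref{nelson} now provides $U$.

\textbf{2nd Step}: We prove (1). Fix $\xi\in\g$, and let $Q_t$ be the unitary group on $\mathbf L$ induced by the flows of $D_\xi$ on the $P_j$. For $u\in\A_0$, Taylor's formula and Lemma \ref{bochner} (1) give $\|Q_tu-u-tD_\xi u\|\le Ct^2$. Consider the generator of $Q_t$ on the closed subspace of $\mathbf L$ where $Q_t$ is strongly continuous. It is closed and extends $D_\xi|_{\A_0}$. So it extends $D_\xi|_{\HH^1}$, and hence the closure of $D_\xi|_\A$, which generates $U(\exp t\xi)$. It follows that $Q_{-t}U(\exp t\xi)u$ has derivative zero for $u\in\A$. Thus $Q_t=U(\exp t\xi)$ on $\HH$.

In particular, for $\xi\in\fk$ the operator $U(\exp\xi)$ is given by the action of $K$. The kernel of the universal covering of $G$ lies in the connected subgroup with Lie algebra $\fk$. So $U$ descends to $G$, and (1) follows by writing $g=\exp(\xi)k$.

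\textbf{3rd Step}: We prove (2). Let $\overline D_\xi$ be the generator of $U(\exp t\xi)$; it extends $D_\xi|_{\HH^1}$. For $u\in\HH^1$ the vector $u'=U(g)u$ lies in the domain of every $\overline D_\eta$, and $\overline D_\eta u'=U(g)D_{\Ad(g^{-1})\eta}u$. For $w\in\A$ we then have
$$
|\langle u',\Delta w\rangle|=\Big|\sum_a\langle\overline D_au',D_aw\rangle\Big|\le C\|(-\Delta)^{1/2}w\| .
$$
By the spectral theorem, $u'\in\HH^1$.
\end{proof}

\subsection{Proof of non-collapsing}

For a real vector $u\in\HH^1$, we regard $Du:\xi\mapsto D_\xi u$ as an element of $L^2(\Omega,\g^*)$. For a countable family of real vectors $u^i\in\A_0$, consider the subspaces
$$
V(\mathbf p)=\operatorname{span}_i\,Du^i(\mathbf p)\subset\g^*,\qquad \mathbf p\in\Omega .
$$
A countable union of countable families is countable, so we can choose the family to maximize $\int\dim V\,d\mu$. Then $Du\in V$ almost everywhere for each real $u\in\A_0$, and by density for each real $u\in\HH^1$.

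\begin{lemm}\label{span}
$V=\g^*$ almost everywhere.
\end{lemm}

\begin{proof}
\textbf{1st Step}: We show that $V$ is $0$ or $\g^*$ at almost every point. By Proposition \ref{rep},
$$
D(U(g)u^i)(\mathbf p)=\Ad^*(g)\,Du^i(\mathbf p\cdot g).
$$
Hence $\Ad^*(g)V(\mathbf p\cdot g)\subset V(\mathbf p)$ almost everywhere. Since $\mathbf p\mapsto\mathbf p\cdot g$ preserves $\mu$, both sides have the same mean dimension, so they are equal. The law of $V$ is therefore a $G$-invariant probability measure on the union of the Grassmannians of $\g^*$.

We now follow \cite{Fur76}. If $\Ad^*(g)$ is unipotent, then the orbit of any subspace under the positive powers of $g$ converges to a fixed point, because its Pl\"ucker coordinates are polynomials in the exponent. By Poincar\'e recurrence, $V$ is almost surely fixed by $g$. Countably many unipotent elements generate a dense subgroup of $G$. So $V$ is almost surely $G$-invariant, and the claim follows since $\g$ is simple.

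\textbf{2nd Step}: We show that $\mu\{V=0\}=0$. Let $S_j\subset M_j$ be a maximal $1$-separated set. Put $\rho_j=d(\cdot,S_j)\le1$ and $f_j=\rho_j^2$, so that $|\nabla f_j|=2\rho_j$ almost everywhere.

By Laplacian comparison, $\Delta f_j\le C$ as distributions. As $\Delta f_j$ has total mass zero, its total variation with respect to $\mu$ is at most $2C$. Laplacian comparison also gives $T_t\big(\min\{1,d(x,\cdot)^2\}\big)(x)\le Ct$, and so $\|T_tf_j-f_j\|_\infty\le C\sqrt t$. Take $\psi$ supported in $(0,t)$ and put $u_j=T_\psi f_j$. Then $u=(u_j)\in\A_0$, and
$$
\|\nabla(u_j-f_j)\|_2^2=-\int(u_j-f_j)\,\Delta(u_j-f_j)\,d\mu\le C\sqrt t .
$$

For $s\in S_j$, choose a point $y$ at distance $\ell=\min\{1/8,1/(2\Lambda)\}$ from $s$. If $r<\ell/2$, the ball $B(s,r)$ lies in an annulus of width $2r$ around $y$. The Bishop-Gromov inequality then gives $\vol B(s,r)\le Cr\vol B(s,1/2)$. The balls $B(s,1/2)$ are disjoint, so $\mu\{\rho_j<r\}\le Cr$. Altogether,
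$$
\mu\{V=0\}\le\mu\{Du=0\}\le Cr+C\sqrt t/r^2 .
$$
Let $t\to0$ and then $r\to0$.
\end{proof}

Put $M^{<v}=\{x\in M\mid\vol B(x,1)<v\}$. The next lemma says that this set cannot carry $q=\dim P$ independent functions with controlled second derivatives.

\begin{lemm}\label{jacobian}
Let $M$ be an $\Sy$-manifold with $\Ric\ge-\Lambda$, and let $u:P\to\R^q$ be smooth. Let $\chi\ge0$ be a smooth function with compact support on the space of $q\times q$ matrices. Then, with $C=C(\Sy,\Lambda,\chi)$,
$$
\int_{\pi^{-1}(M^{<v})}\chi(Du)\det(Du)^2\,d\mu\le Cv^{1/q}\big(1+\|D^2u\|_2\big).
$$
\end{lemm}

\begin{proof}
Let $x\in M^{<v}$ and $B=B(x,2)$, so that $\vol B\le Cv$. Let $\zeta\ge0$ be a cut-off function supported in $B$, equal to $1$ on $B(x,1)$, with $|\nabla\zeta|\le2$. Put
$$
\Phi=\zeta\,\chi(Du)\det(Du),\qquad h(y)=\sum_{u(p)=y}|\Phi(p)|\quad(y\in\R^q).
$$
The sign of $\Phi$ is that of the Jacobian of $u$. So the area formula gives, for every bounded function $w$,
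$$
\int_{\R^q}hw\,dy=\int_P\Phi\,w(u)\,du^1\wedge\dots\wedge du^q .
$$
Take for $w$ a partial derivative of a test function and apply Stokes' theorem. Since $Du$ is bounded on the support of $\Phi$, we find that the total variation of $\nabla h$ is at most $C\int_{\pi^{-1}B}(1+|D^2u|)\,d\vol$.

By the area formula again, $\{h\ne0\}$ has Lebesgue measure at most $C\vol B\le Cv$. H\"older's inequality and the Sobolev inequality for functions of bounded variation on $\R^q$ now yield
$$
\int_P\zeta\,\chi(Du)\det(Du)^2\,d\vol=\int_{\R^q}h\,dy\le Cv^{1/q}\int_{\pi^{-1}B}(1+|D^2u|)\,d\vol .
$$
Sum this over a maximal $1$-separated subset of $M^{<v}$. The balls $B$ have bounded overlap, and the lemma follows.
\end{proof}

\begin{prop}\label{noncollapse}
For every $\varepsilon>0$ there are $v,\delta>0$, depending only on $\Sy$, $\Lambda$ and $\varepsilon$, such that $\mu(M^{<v})\le\varepsilon$ for every $\Sy$-manifold with $\Ric\ge-\Lambda$, $\diam M\ge\Lambda^{-1}$ and $\W(M)\le\delta$.
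\end{prop}

\begin{proof}
Otherwise there is a sequence as in Notation \ref{nota} with $\mu(M_j^{<1/j})>\varepsilon$. The preimages of these sets in $P_j$ define a subset $Z\subset\Omega$ with $\mu(Z)\ge\varepsilon$. Let $u$ be any $q$-tuple taken from the family $(u^i)$. By Lemmas \ref{bochner} (1) and \ref{jacobian}, we have $\int_Z\chi(Du)\det(Du)^2\,d\mu=0$ for every $\chi$. So $\det Du=0$ almost everywhere on $Z$. There are countably many such tuples, and this contradicts Lemma \ref{span}.
\end{proof}

\subsection{Identification of the limit}

\begin{lemm}\label{action}
For all $g,h\in G$, we have $\int_{P_j}d\big(E_{p\cdot g}(ho),E_p(gho)\big)\,d\mu(p)\to0$.
\end{lemm}

\begin{proof}
The two points are $\pi((p\cdot g)\cdot h)$ and $\pi(p\cdot(gh))$. Their distance is at most a constant $L=L(g,h)$. If $f_j:M_j\to[0,1]$ are $1$-Lipschitz, then $f=(f_j\circ\pi)\in\HH$ by Lemma \ref{member}. The identity $U(g)U(h)f=U(gh)f$ says that the difference of the values of $f_j$ at the two points tends to zero in $L^2(P_j)$ along the ultrafilter. Since the ultrafilter is arbitrary, it tends to zero.

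Fix $0<r<1/3$. By the Bishop-Gromov inequality, a maximal $r$-separated subset of $M_j$ is a union of $(L+2)$-separated sets $S_j^i$, whose number is bounded independently of $j$. Put $f_j^i=\min\{1,d(\cdot,S_j^i)\}$. If $4r\le d(x,y)\le L$, choose $i$ with $f_j^i(x)\le r$; then $f_j^i(y)\ge3r$. Applying the first paragraph to the $f_j^i$, we see that the two points are $4r$-close with probability tending to $1$.
\end{proof}

\begin{theo}\label{limit}
For every $\varepsilon>0$ there is $v=v(\Sy,\Lambda,\varepsilon)>0$ with the following property. For any sequence as in Notation \ref{nota} there are measurable sets $M_j^\circ\subset M_j$, with $\mu(M_j^\circ)\ge1-\varepsilon$ for large $j$, such that every sequence $x_j\in M_j^\circ$ satisfies:
\begin{enumerate}
\item $\vol B(x_j,1)\ge v$;
\item $\int_{B(x_j,R)}|W|^2\,d\vol\to0$ for every $R$;
\item a subsequence of $(M_j,x_j)$ converges to $(\Gamma\backslash\Sy,\Gamma o)$ for some discrete subgroup $\Gamma\subset G$.
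\end{enumerate}
\end{theo}

\begin{proof}
\textbf{1st Step}: We choose $M_j^\circ$. Fix a $K$-invariant probability measure $\lambda$ on $\Sy$ with positive continuous density. Let $x,y\in M_j$, with $y$ outside the cut locus of $x$. Choose a frame $p$ at $x$. Let $p\xi$ be the initial vector of the minimizing geodesic from $x$ to $y$, and let $g=\exp\xi$. Put
$$
\beta(x,y)=\int_\Sy\min\big\{1,\,d(E_{p\cdot g}z,E_p(gz))\big\}\,d\lambda(z).
$$
This does not depend on $p$, because $\lambda$ is $K$-invariant. Consider the following functions of $x$:
\begin{gather*}
a^1_R=\int_{B(x,R)}\beta(x,y)\,dy,\qquad a^2_R=\iint_{B(x,R)^2}\beta(y,y')\,dy\,dy',\qquad a^3_R=\int_{B(x,R)}|W|^2\,dy,\\
a^4=\iint_{\Sy\times\Sy}\min\big\{1,\,\big(d(E_pz,E_pz')-d(z,z')\big)_+\big\}\,d\lambda(z)\,d\lambda(z'),
\end{gather*}
where $dy$ is the unnormalized volume. We claim that their means tend to zero.

The Jacobian of the exponential map is bounded inside the cut locus on balls of radius $R$. So the claim for $a_R^1$ follows from Lemma \ref{action} and dominated convergence. For $F\ge0$, Fubini's theorem and Bishop's inequality give
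$$
\int\int_{B(x,R)}F(y)\,dy\,d\mu(x)\le C_R\int F\,d\mu .
$$
Taking $F=a^1_{2R}$ and $F=|W|^2$ proves the claim for $a_R^2$ and $a_R^3$. For $a^4$, write $z=go$ and $z'=gho$. Since $E_pz=E_{p\cdot g}o$, we have
$$
d(E_pz,E_pz')\le d(z,z')+d\big(E_{p\cdot g}(ho),E_p(gho)\big),
$$
and Lemma \ref{action} applies again.

By Chebyshev's inequality and a diagonal argument, there are sets $M_j'$ with $\mu(M_j')\to1$ on which each of these functions tends to zero uniformly. Let $v$ be given by Proposition \ref{noncollapse} for $\varepsilon/2$, and put $M_j^\circ=M_j'\setminus M_j^{<v}$. Then (1) and (2) hold.

\textbf{2nd Step}: We construct a map from $\Sy$ to the limit. Let $x_j\in M_j^\circ$ and choose frames $p_j$ at $x_j$. We pass to subsequences without further mention. Thus $(M_j,x_j)\to(Y,y_0)$, and we realize the convergence in a proper metric space $\widehat Y$.

The images of $\lambda$ under $z\mapsto(z,E_{p_j}z)$ form a tight family, so they converge to a measure on $\Sy\times\widehat Y$. Since $a^4(x_j)\to0$, any two points $(z,y)$ and $(z',y')$ of its support satisfy $d(y,y')\le d(z,z')$. So the support is the graph of a $1$-Lipschitz map $\varphi:\Sy\to Y$, and $E_{p_j}\to\varphi$ in $\lambda$-measure. We have $\varphi(o)=y_0$.

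We will use the following remark. If maps $E_j$ converge in measure to a continuous map $E$, and $g_j\to g$ in $G$, then $E_j\circ g_j\to E\circ g$ in measure. Define a closed subgroup
$$
\Gamma=\{\gamma\in G\mid\varphi\circ\gamma=\varphi\}.
$$
Then $\varphi$ induces a $1$-Lipschitz map $\bar\varphi:\Gamma\backslash\Sy\to Y$.

\textbf{3rd Step}: We construct an isometric section of $\bar\varphi$. Let $(y^i)$ be a dense sequence in $Y$. There are points $y_j^i\in M_j$ converging to $y^i$ such that
$$
\beta(x_j,y_j^i)\to0,\qquad\beta(y_j^i,y_j^l)\to0\quad(i\ne l).
$$
Indeed, for finitely many $i$ and a fixed $r>0$, choose the $y_j^i$ independently at random in balls of radius $r$ whose centers converge to $y^i$. By (1), the volumes of these balls are bounded below. Hence the expectations of the above quantities are at most $C(a_R^1+a_R^2)(x_j)\to0$ for a suitable $R$. A diagonal argument gives the points.

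Let $g_j^i\in\exp\fp$ represent, in the frame $p_j$, the minimizing geodesic from $x_j$ to $y_j^i$. Put $p_j^i=p_j\cdot g_j^i$. We may assume that $g_j^i\to g^i$. Since $\beta(x_j,y_j^i)\to0$, we have
\begin{equation}\label{conv}
E_{p_j^i}\to\varphi\circ g^i\quad\text{in measure}.
\end{equation}
As $d(E_{p_j^i}z,y_j^i)\le d(z,o)$, this implies $\varphi(g^io)=y^i$.

Now fix $i\ne l$. Let $h_j\in\exp\fp$ represent, in the frame $p_j^i$, the minimizing geodesic from $y_j^i$ to $y_j^l$. Then $p_j^i\cdot h_j=p_j^lk_j$ for some $k_j\in K$. We may assume that $h_j\to h$ and $k_j\to k$. Since $\beta(y_j^i,y_j^l)\to0$, the maps $E_{p_j^l}\circ k_j$ and $E_{p_j^i}\circ h_j$ have the same limit. By (\ref{conv}), this means
$$
\varphi\circ g^lk=\varphi\circ g^ih .
$$
So $g^lk(g^ih)^{-1}\in\Gamma$, and therefore
$$
d(\Gamma g^io,\Gamma g^lo)\le d(g^io,g^iho)=d(y^i,y^l).
$$
Thus $y^i\mapsto\Gamma g^io$ extends to a $1$-Lipschitz map $\sigma:Y\to\Gamma\backslash\Sy$ with $\bar\varphi\circ\sigma=\mathrm{id}$. It is an isometric embedding. Since $d(o,g^io)=d(y_0,y^i)$, it sends $y_0$ to $\Gamma o$.

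\textbf{4th Step}: We show that $\Gamma$ is discrete and that $\sigma$ is onto. If $\dim\Gamma>0$, then the orbits of $\Gamma$ have positive dimension outside a null set. Eilenberg's inequality then gives $\mathcal H^N(\Gamma\backslash\Sy)=0$. But $\mathcal H^N(Y)>0$ by Theorem \ref{CC} (1). So $\Gamma$ is discrete.

The manifold part $O$ of the orbifold $\Gamma\backslash\Sy$ is dense, and it is connected because $\Gamma$ preserves the orientation. The set $\sigma(Y)$ is closed, and any two of its points are joined inside it by a minimizing geodesic. So $\sigma(Y)\cap O$ is locally convex. It has positive volume, and hence non-empty interior.

If $\sigma$ is not onto, this interior has a boundary point in $O$. The tangent cone of $\sigma(Y)$ at such a point is a convex cone in $\R^N$ with non-empty interior, different from $\R^N$. At almost every point of its boundary, this cone has a half-space as tangent cone. This contradicts Theorem \ref{CC} (1), and (3) is proved.
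\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Take $v$ from Theorem \ref{limit}. If no $\delta$ works for some $R$, there is a sequence as in Notation \ref{nota} for which $M_j^\circ$ contains a point violating the conclusion, for all large $j$. This contradicts Theorem \ref{limit}.
\end{proof}

\subsection{End of the proof of Theorem \ref{A}}\label{end}

Let $X_j$ be $n$-dimensional manifolds with ample canonical bundles and $\MY(X_j)\to0$. By (\ref{CW}), they satisfy the conditions of Notation \ref{nota} with $\Sy=\B$ and $\Lambda=\Lambda(n)$. Let $x_j\in X_j^\circ$, and let $(Y,y_0)=(\Gamma\backslash\B,\Gamma o)$ be a limit given by Theorem \ref{limit}.

The set $Y_{\rm reg}$ is the manifold part of the orbifold $Y$, and the convergence is smooth on it. The complex structures subconverge to a parallel complex structure on $Y_{\rm reg}$. Since the holonomy of $\B$ is $U(n)$, this is the standard one up to sign. Replacing $\Gamma$ by its complex conjugate if necessary, we may assume that it is the standard one.

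\begin{lemm}\label{free}
$\Gamma$ acts freely on $\B$.
\end{lemm}

\begin{proof}
Suppose not. Among the points of $\B$ with nontrivial stabilizer, choose one whose stabilizer $\Gamma_0$ has a fixed set of maximal dimension $n-k$. Let $y\in Y$ be its image. Move this point to the origin, so that $\Gamma_0\subset U(n)$. In suitable linear coordinates $(z,w)\in\C^{n-k}\times\C^k$, the group $\Gamma_0$ acts trivially on $z$. By maximality, it acts freely on $\{w\ne0\}$.

If $k\le2$, the tangent cone at $y$ splits off $\R^{2n-4}$. For $y_j\to y$, Theorem \ref{limit} (2) gives
$$
\limsup_j\int_{B(y_j,r)}|\Rm|^2\,d\vol\le Cr^{2n}.
$$
By Theorem \ref{CC} (3), $y$ is a regular point, which is a contradiction. From now on $k\ge3$.

\textbf{1st Step}: We construct holomorphic sections, following \cite{DS14}. Let $m$ be a large multiple of $|\Gamma_0|$. The section $e=(dz\wedge dw)^{\otimes m}$ is $\Gamma_0$-invariant. After multiplying it by a constant, we have $|e|^2=(1-|z|^2-|w|^2)^{(n+1)m}$. Let $\chi$ be a fixed radial cut-off function, equal to $1$ near the origin and supported in an orbifold chart at $y$. Put $\sigma^0=\chi e$ and $\sigma^a=\chi z_ae$ for $1\le a\le n-k$. Then $\|\bar\partial\sigma^a\|_{L^2}\le C\exp(-cm)$ for some $c>0$.

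There are cut-off functions vanishing near $\{w=0\}$ whose gradients are arbitrarily small in $L^2$. We multiply the $\sigma^a$ by such functions and transplant them to $X_j$, using the smooth convergence on $Y_{\rm reg}$. H\"ormander's estimate on $X_j$ then corrects them to holomorphic sections $s_j^a$ of $mK_{X_j}$, with an $L^2$-error at most $C\exp(-cm)$.

The $X_j$ are Einstein and non-collapsed at bounded distance from $x_j$. So for fixed $m$, Moser iteration bounds $|s_j^a|$ and $|\nabla s_j^a|$ near $y$, uniformly in $j$. Hence the $s_j^a$ subconverge, smoothly on the regular part, to invariant holomorphic sections $s^a$ on the chart, and $|s^a_j|\to|s^a|$ uniformly. By the mean value inequality on the ball of radius $m^{-1/2}$, the $1$-jet of $(s^a-\sigma^a)/e$ at the origin tends to zero as $m\to\infty$.

Fix $m$ large. Then $s^0(y)\ne0$. Put $\zeta=(s^a/s^0)_{a\ge1}$ and $\zeta_j=(s_j^a/s_j^0)_{a\ge1}$, and subtract the constant $\zeta(y)$ from both. The functions $(\zeta,w)$ are coordinates near the origin, in which $\Gamma_0$ acts only on $w$. On the regions of $X_j$ converging to a small neighborhood of $y$, the maps $\zeta_j$ are holomorphic and converge uniformly to $\zeta$, and $-\log|s_j^0|^2$ is strictly plurisubharmonic.

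\textbf{2nd Step}: We take a slice. For a small $r>0$, the set
$$
L=\{\zeta=0,\ |w|=r\}/\Gamma_0\cong S^{2k-1}/\Gamma_0
$$
is compact and lies in $Y_{\rm reg}$. On the above regions choose continuous functions $t_j$ which converge uniformly to $|w|$ and agree near $L$ with the transplant of $|w|$. Choose regular values $c_j\to0$ of $\zeta_j$, and put
$$
S_j=\{\zeta_j=c_j,\ t_j\le r\}.
$$
If $k=n$, the equation is empty. The points of $S_j$ accumulate only on $\{\zeta=0,\ |w|\le r\}/\Gamma_0$. So for large $j$ the set $S_j$ is a compact complex manifold of dimension $k$, whose boundary converges smoothly to $L$. This boundary is strongly pseudoconvex, and by Gray's stability theorem it is contactomorphic to $S^{2k-1}/\Gamma_0$. Since $S_j$ carries a strictly plurisubharmonic function, this contradicts Lemma \ref{stein}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $v$ be given by Theorem \ref{limit}. There is $r_0=r_0(n,v)>0$ such that a complete complex hyperbolic manifold has injectivity radius greater than $2r_0$ at every point whose unit ball has volume at least $v$.

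Suppose that no $\delta$ works for some $R$. Then there are $X_j$ as above and points $x_j\in X_j^\circ$ at which the required immersion does not exist. By Lemma \ref{free}, the limit $Y$ is a manifold, so the convergence is smooth on compact subsets. Composing with $\B\to Y$, we obtain local diffeomorphisms $F_j:\B_{R+2}\to X_j$ with $F_j(0)=x_j$. They are injective on $\B_{2r_0}$, and the pulled-back metrics and complex structures $J_j$ converge smoothly to the standard ones.

For large $j$, the function $|z|^2$ is strictly plurisubharmonic for $J_j$ on $\overline\B_{R+1}$. H\"ormander's estimate and interior regularity then give $J_j$-holomorphic maps $z_j:\B_{R+1}\to\C^n$, with $z_j(0)=0$, which converge to the identity smoothly on compact subsets. For large $j$, the map $\phi=F_j\circ z_j^{-1}$ is defined on $\B_R$ and has the required properties. This is a contradiction.
\end{proof}

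\section{Applications}

\subsection{Holomorphic maps from the ball to the disc}

Give the unit disc $\mathbb D$ the metric with $\Ric(\omega_{\mathbb D})=-\omega_{\mathbb D}$. For a holomorphic map $\Phi:\B\to\mathbb D$, put $u_\Phi=\operatorname{tr}_{\omega_\B}\Phi^*\omega_{\mathbb D}$. We have $\omega_\B=-(n+1)\sqrt{-1}\,\partial\bar\partial\log(1-|z|^2)$, and $\omega_{\mathbb D}$ is the case $n=1$ of this formula. So the Schwarz lemma gives $u_\Phi\le2/(n+1)$. The following lemma improves this on average; compare \cite{KM10}.

\begin{lemm}\label{schwarz}
For $n\ge2$ there is $\kappa_n<2/(n+1)$ such that, for every holomorphic map $\Phi:\B\to\mathbb D$, the average of $u_\Phi(\exp_0\xi)$ over the unit ball of $T_0\B$ is at most $\kappa_n$.
\end{lemm}

\begin{proof}
We may normalize $\Phi(0)=0$. By Montel's theorem the supremum of the average is attained. So it suffices to show that $u_\Phi$ cannot be a positive constant on an open set.

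Suppose that it is. Let $Z$ be a fibre of $\Phi$ in this open set, with normal bundle $\mathcal N$ and second fundamental form $\mathrm{II}$. The section $d\Phi$ of $\mathcal N^*$ is holomorphic of constant length, so $\mathcal N$ is flat. On the other hand, the curvature of $\mathcal N$ in a tangent direction $\xi$ equals $|\mathrm{II}(\xi,\cdot)|^2-c|\xi|^2$, where $-c<0$ is the orthogonal bisectional curvature of $\B$. Hence $\mathrm{II}:T_Z\to T_Z^*\otimes\mathcal N$ is $\sqrt c$ times an isometry.

Since $\B$ has constant holomorphic sectional curvature, the Codazzi equation says that $\mathrm{II}$ is holomorphic. Thus $\det\mathrm{II}$ is a holomorphic section of $K_Z^{2}\otimes\mathcal N^{n-1}$ of constant nonzero length, and so $K_Z$ is flat. But $Z$ has negative Ricci curvature by the Gauss equation.
\end{proof}

\subsection{Proof of Theorem \ref{C}}\label{secC}

\begin{proof}
(1) Let $\omega_\Sigma$ satisfy $\Ric(\omega_\Sigma)=-\omega_\Sigma$, and put $u=\operatorname{tr}_{\omega_X}f^*\omega_\Sigma$. Yau's Schwarz lemma \cite{Yau78} gives $0\le u\le1$. Moreover,
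\begin{equation}\label{degree}
\int_Xu\,d\mu=\frac{n\,f^*K_\Sigma\cdot K_X^{n-1}}{K_X^n}=\frac{n(2b-2)K_F^{n-1}}{K_X^n}.
\end{equation}
Let $\bar u(x)$ be the average of $u(\exp_x\xi)$ over the unit ball of $T_xX$. The geodesic flow preserves the Liouville measure, so $\int\bar u\,d\mu=\int u\,d\mu$.

Put $\eta=\frac13\big(\frac2{n+1}-\kappa_n\big)$. We claim that there are $\varepsilon\le\eta$ and $R$, depending only on $n$, such that $\bar u(x)\le\kappa_n+\eta$ whenever $x$ is the center of an immersion $\phi$ satisfying condition (1) of Theorem \ref{A}. Otherwise there are counterexamples with $\varepsilon_j\to0$ and $R_j\to\infty$. Lift $f_j\circ\phi_j$ to a map $\Phi_j:\B_{R_j}\to\mathbb D$ with $\Phi_j(0)=0$. These maps subconverge to a map $\Phi:\B\to\mathbb D$. The metrics $\phi_j^*\omega_{X_j}$ converge to $\omega_\B$ in $C^2$, so their exponential maps converge as well. Then $\Phi$ violates Lemma \ref{schwarz}.

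Let $\delta_n=\delta(n,\varepsilon,R)$ be given by Theorem \ref{A}. If $\MY(X)\le\delta_n$, then $\bar u\le\kappa_n+\eta$ on $X^\circ$, and $\bar u\le1$ elsewhere. Therefore
$$
\int_Xu\,d\mu\le\kappa_n+\eta+\varepsilon\le\frac2{n+1}-\eta .
$$
Together with (\ref{degree}), this proves (1).

(2) It is well known that the base and the fibre of a Kodaira fibration have genus at least $2$, and that $K_X$ is ample. The Euler number is multiplicative in fibre bundles, so $c_2=(2b-2)\deg K_F$. If $\MY(X)\le\delta_2$, then (1) gives $c_1^2\ge(3+\theta_2)c_2$, which contradicts the Miyaoka-Yau inequality. Hence $6c_2-2c_1^2>\delta_2c_1^2$, that is,
$$
c_1^2<\frac{6}{2+\delta_2}\,c_2 . \qedhere
$$
\end{proof}

The last example shows that the exceptional set in Theorem \ref{A} cannot be removed.

\begin{exam}[cf.\ \cite{Som84}]\label{example}
Let $Y\to\Sigma$ be a fibration of a compact two-dimensional ball quotient over a curve of genus at least $2$, with fibres of genus $g$. Take an \'etale cover of $\Sigma$ of degree $k$, followed by a double cover branched at two general points. Let $X_k$ be the resulting base change of $Y$. Its canonical bundle is ample, and
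$$
c_1^2(X_k)=2k\,c_1^2(Y)+4(2g-2),\qquad c_2(X_k)=2k\,c_2(Y)+2(2g-2).
$$
So $0<\MY(X_k)\to0$. The two ramified fibres are fixed by an involution, so they are totally geodesic for $\omega_{X_k}$. They have self-intersection zero. Hence the orthogonal bisectional curvature vanishes somewhere on them, and $X_k^\circ\ne X_k$ when $\varepsilon$ is small.
\end{exam}

\end{document}
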